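\documentclass[a4paper,10pt,leqno]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bB}{\mathbf B}
\newcommand{\M}{\mathbf M}
\newcommand{\rr}{\mathfrak r}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Uniqueness of tangent cones for $2$-dimensional area-minimizing Legendrian currents}
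\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that an integral current which minimizes area among the Legendrian currents of a contact $5$-manifold, for a compatible metric, has a unique tangent cone at every interior point and approaches it at a power rate. The cone is a sum of Lagrangian planes and Schoen--Wolfson cones. Nothing is assumed about multiplicity or topology. The proof splits the cross sections into closed curves and establishes an epiperimetric inequality for a single curve.
\end{abstract}

\section{Introduction}

This paper is devoted to the following theorem, whose terminology is explained in Section \ref{s:2}.

\begin{Theorem}\label{t:main}
Let $T$ be an area-minimizing Legendrian current in a contact $5$-manifold with a H\"older continuous compatible metric, and let $x\in\spt T\setminus\spt\partial T$. In a normalized chart at $x$, the rescalings $T_r:=(\delta_{1/r})_\sharp T$ converge as $r\downarrow0$ to an area-minimizing Legendrian cone $S\subset\C^2\times\{0\}$, at a power rate. Moreover $S=S_1+\dots+S_J$, where the supports of the $S_j$ meet only at the origin and each $S_j$ is either a Lagrangian plane with positive integer multiplicity or a Schoen--Wolfson cone with multiplicity one.
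\end{Theorem}

Call a point \emph{regular} if near it the current is an integer multiple of an embedded $C^1$ surface.

\begin{Corollary}\label{c:main}
Let $T$, $x$ and $S$ be as in Theorem \ref{t:main}.
\begin{itemize}
\item[(i)] Near $x$ we have $T=T_1+\dots+T_J$, where $T_j$ is area minimizing with tangent cone $S_j$ and the supports of the $T_j$ meet only at $x$.
\item[(ii)] If $S_j$ has multiplicity one, then $T_j$ is regular in a punctured neighborhood of $x$, and also at $x$ when $S_j$ is a plane. Thus a singular point of $T$ is isolated unless its tangent cone contains a plane of multiplicity at least two.
\item[(iii)] At all but countably many interior points the tangent cone is a multiple of a single plane.
\end{itemize}
\end{Corollary}

Schoen and Wolfson \cite{SW1,SW2} proposed minimizing area under the Lagrangian or Legendrian constraint as a way to construct minimal Lagrangian surfaces. In \cite{SW2} they treated maps from a fixed surface. They found a monotonicity formula and proved that minimizers are smooth immersions away from isolated branch points and conical singularities. Rivi\`ere \cite{Riv} gave a simpler monotonicity formula, and Pigati and Rivi\`ere \cite{PR} developed a theory of parametrized critical points. These regularity theorems use a conformal parametrization, which a current need not have. For currents, Orriols \cite{Orr} proved in every dimension that minimizers exist and are regular on an open dense set. To our knowledge, uniqueness of tangent cones at the remaining points was open.

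Without the constraint, uniqueness in dimension two is White's theorem \cite{White}, the starting point of Chang's regularity theorem \cite{Chang}. It was extended to almost minimizers in \cite{DSS}, to boundary points by Hirsch and Marini \cite{HM}, and to boundaries of any multiplicity by De Lellis, Nardulli and Steinbr\"uchel \cite{DNS}, who applied it in \cite{DNS2}. These results do not cover our situation, and neither does the theory of stationary varifolds: a Schoen--Wolfson cone has mean curvature of order $1/|z|$.

We follow the scheme of \cite{DNS}: split the cross section into simple curves, fill the short ones by the isoperimetric inequality, and apply an epiperimetric inequality to each of the others. The constraint creates two difficulties. First, the cone over a cross section is usually not Legendrian, so the inequality for a single curve needs a new construction. Second, the remainder in the monotonicity formula vanishes on certain spirals, so its decay would not by itself give uniqueness. We use the decomposition a second time to exclude them.

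We do not estimate the size of the set of flat singular points of higher multiplicity, and we do not decide which Schoen--Wolfson cones are minimizing.

\subsection{Acknowledgement of sources}
The decomposition into curves and their approximation by Lipschitz graphs go back to \cite{White}. The test function in Proposition \ref{p:mono} is that of \cite{Riv}. The cones of Section \ref{s:4} and their stability criterion are due to \cite{SW2}; we give proofs because we must start from Lipschitz curves. Deforming a link along the radius to build a competitor is a familiar device, see \cite{ESV}.

\section{Almost minimizers and power rate of convergence}\label{s:2}

Our references for currents are \cite{Federer,Simon}. Let $\langle\cdot,\cdot\rangle$ be the real scalar product of $\C^2$. On the Heisenberg group $\C^2\times\R$ we have
\[
\lambda=dt-\langle iz,dz\rangle,\qquad (z,t)\cdot(z',t')=(z+z',t+t'+\langle iz,z'\rangle),\qquad \delta_r(z,t)=(rz,r^2t).
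\]
Lengths and masses refer to the metric $|dz|^2+\lambda^2$. Like $\lambda$, it is preserved by left translations and by unitary maps of $z$. We set $\rho=|z|$ and define, away from the origin,
\[
\rho^2+2it=e^{\ell+i\psi},\qquad |\psi|\le\tfrac\pi2,\qquad \rr=e^{\ell/2}.
\]
Then $\rr(x^{-1}\cdot x')$ is the Kor\'anyi distance. Its open balls are $\bB_r(x)$, and $\bB_r=\bB_r(0)$.

A Lipschitz map or an integral $1$-current is \emph{horizontal} if $\lambda$ vanishes along it. An integral $2$-current is \emph{Legendrian} if $\lambda$ and $d\lambda$ vanish on almost all its tangent planes. Horizontal Lipschitz images of surfaces are examples. The map $dz$ identifies such tangent planes isometrically with Lagrangian planes, and $\nabla$ denotes the gradient along them. We write $\mathbf d$ for the flat distance in $\bB_1$, with no constraint on the fillings.

For positive integers $p,q$ the curve
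\[
\gamma_{p,q}(\theta)=\Big(\sqrt{\tfrac q{p+q}}\,e^{ip\theta},\ \sqrt{\tfrac p{p+q}}\,e^{-iq\theta},\ 0\Big),\qquad\theta\in\mathbb S^1=\R/2\pi\mathbb Z,
\]
is horizontal and has length $2\pi\sqrt{pq}$. If $p=q$, it covers $p$ times the unit circle of a Lagrangian plane. If $|p-q|=1$, it is simple, and we call any unitary image of the cone over it a \emph{Schoen--Wolfson cone}.

A metric $g$ on a contact distribution is \emph{compatible} if locally $g=d\lambda'(\cdot,J\cdot)$ for a smooth contact form $\lambda'$ and a complex structure $J$ on the distribution. Sasakian metrics are examples. A \emph{normalized chart} at $x$ is a Darboux chart centered at $x$ in which $\lambda'=-\lambda/2$ and $g=|dz|^2$ at the origin. A Legendrian current is \emph{area minimizing} if, locally, its $g$-mass cannot be lowered by adding a compactly supported Legendrian cycle.

\begin{Definition}
Let $\mu\in[0,1]$ and $\alpha>0$. A Legendrian current $T$ without boundary in $\bB_1$ is \emph{$(\mu,\alpha)$-almost minimizing at $0$} if
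\[
\|T\|(\bB_r)\le(1+\mu^2r^{2\alpha})\|T+R\|(\bB_r)
\]
for all $r\le1$ and all Legendrian cycles $R$ with compact support in $\bB_r$.
\end{Definition}

\begin{Theorem}\label{t:precise}
Given $\Lambda\ge1$ and $\alpha>0$, there are $\eps_0,\beta,C>0$ for which the following holds. Suppose that
\begin{itemize}
\item[(a)] $T$ is $(\mu,\alpha)$-almost minimizing at $0\in\spt T$;
\item[(b)] $\|T\|(\bB_r)\le\Lambda r^2$ for $r\le1$, and $\|T\|(\bB_r(x))\ge r^2/\Lambda$ whenever $x\in\spt T$ and $\bB_r(x)\subset\bB_1$;
\item[(c)] $\mu+\int_{\bB_1}|\nabla\psi|^2\,d\|T\|\le\eps_0$.
\end{itemize}
Then there is a cone $S$ as in Theorem \ref{t:main} such that, for $r\le1$,
\begin{align}
\int_{\bB_r}\Big(|\nabla\psi|^2+\frac{\psi^2}{\rr^2}\Big)d\|T\|&\le Cr^{2\beta},\label{e:decay}\\
\mathbf d(T_r,S)&\le Cr^\beta.\label{e:flat}
\end{align}
Moreover $\|T_r\|\rightharpoonup\|S\|$, and $\spt T_r\to\spt S$ locally in the Hausdorff sense.
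\end{Theorem}

The next section reduces Theorem \ref{t:main} to this statement.

\section{Fillings and monotonicity formula}

We use the following known result.

\begin{Theorem}[\cite{Allcock}; see also \cite{Magnani,WY}]\label{t:iso}
There is a constant $C$ such that any two points $x,x'$ are joined by a horizontal curve of length at most $C\rr(x^{-1}\cdot x')$, and every closed horizontal Lipschitz curve of length $L$ bounds a horizontal Lipschitz disk of area at most $CL^2$, lying within distance $CL$ of the curve.
\end{Theorem}

By \cite[4.2.25]{Federer}, a compactly supported integral $1$-cycle can be written as
\begin{equation}\label{e:dec}
Z=\sum_i\cur{\gamma_i},\qquad\|Z\|=\sum_i\|\cur{\gamma_i}\|,
\end{equation}
with simple closed Lipschitz curves $\gamma_i$. If $Z$ is horizontal, so are the $\gamma_i$. Hence $Z$ bounds a Legendrian current of mass at most $C\M(Z)^2$, lying within distance $C\M(Z)$ of $\spt Z$.

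Let $\Fill(Z)$ be the infimum of the masses of compactly supported Legendrian currents with boundary $Z$. It is subadditive, also over series with summable masses and uniformly bounded supports. If $\rho$ and $t$ are constant on a closed horizontal curve $\gamma$ of length $L(\gamma)$, the cone over $\gamma$ with vertex $(0,t)$ is horizontal, so
\begin{equation}\label{e:cone}
\Fill(\gamma)\le\tfrac12\rho L(\gamma).
\end{equation}

On a Legendrian plane, $\nabla(\rho^2/2)$ and $\nabla t$ are the tangential parts of $z$ and $iz$. In particular $|\nabla t|$ is the length of the normal part of $z$, and
\begin{equation}\label{e:grad}
|\nabla\rho|^2+\rho^{-2}|\nabla t|^2=1,\qquad|\nabla\ell|^2+|\nabla\psi|^2=4e^{-\ell}\cos\psi,\qquad|\nabla\rr|\le\sqrt{\cos\psi}=\rho/\rr.
\end{equation}

\begin{Lemma}\label{l:comp}
Assume (a) and (b) of Theorem \ref{t:precise}. There is $r_1=r_1(\Lambda)\in(0,\frac14)$ such that, if $r\le2r_1$, $\Omega\subset\bB_r$, and $T\res\Omega$ is integral with horizontal boundary, then
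\[
\|T\|(\Omega)\le\Fill(\partial(T\res\Omega))+C\mu r^{2+\alpha}.
\]
\end{Lemma}

\begin{proof}
It is enough to consider fillings $H$ with $\M(H)\le\Lambda r^2$. Put $V(s)=\|H\|(\{\rr>s\})$. The slice of $H$ at $\rr=s$ has mass at most $|V'(s)|$. For any fixed $C_0$, the inequality $V<C_0|V'|^2$ cannot hold almost everywhere on an interval longer than $2\sqrt{C_0\Lambda}\,r$. So at some radius $s\in(r,C(\Lambda)r)$ we can replace the part of $H$ outside $\bB_s$ by an isoperimetric filling without increasing the mass. The new filling lies in $\bB_{C'(\Lambda)r}$, and we apply almost minimality in that ball.
\end{proof}

Write $u=\rho^2/2$. For a smooth function $F(u,t)$, the field $X_F=(F_u\,iz-F_t\,z,\ 2uF_u-2F)$ satisfies $\lambda(X_F)=-2F$, and $d\lambda(X_F,\cdot)=2\,dF$ on $\ker\lambda$. Its flow therefore preserves $\ker\lambda$. The flow changes the area of a Legendrian plane at the rate
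\[
\dv X_F=\nabla F_u\cdot\nabla t-\nabla F_t\cdot\nabla u-2F_t.
\]
In the variables $(\ell,\psi)$, the chain rule and \eqref{e:grad} give
\begin{equation}\label{e:div}
\begin{split}
\dv X_F={}&-4e^{-\ell}\partial_\ell(F_\psi\cos\psi+F\sin\psi)+2(F_{\ell\psi}-F_\psi)|\nabla\psi|^2\\
&+(F_{\ell\ell}-F_{\psi\psi}-2F_\ell)\,\nabla\ell\cdot\nabla\psi.
\end{split}
\end{equation}
The last two terms vanish wherever $F$ is a constant multiple of $t$. If $T$ is $(\mu,\alpha)$-almost minimizing at $0$ and $F$ has compact support in $\bB_1$, flowing for times $\pm\mu r^\alpha$ yields
\begin{equation}\label{e:var}
\Big|\int\dv X_F\,d\|T_r\|\Big|\le C_F\,\mu r^\alpha\|T_r\|(\bB_1).
\end{equation}

Fix a smooth function $\eta$ which decreases from $1$ to $0$, with $\spt\eta'\subset(-1,0)$. Put $\eta_r=\eta(\ell-2\log r)$, let primes denote derivatives in $\ell$, and define
\[
\Theta(r)=\frac1{4\pi}\int\Big(-4e^{-\ell}\eta_r'(\cos\psi+\psi\sin\psi)+2\eta_r'|\nabla\psi|^2+(\eta_r''-2\eta_r')\,\psi\,\nabla\ell\cdot\nabla\psi\Big)d\|T\|.
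\]

\begin{Proposition}\label{p:mono}
Let $T$ be $(\mu,\alpha)$-almost minimizing at $0$, with $N:=\sup_{r\le1}r^{-2}\|T\|(\bB_r)<\infty$. For $0<s<r\le1$,
\begin{equation}\label{e:mono}
\Big|\Theta(r)-\Theta(s)-\frac1{2\pi}\int(\eta_r-\eta_s)|\nabla\psi|^2d\|T\|\Big|\le CN\mu r^\alpha.
\end{equation}
The integral $\int_{\bB_1}|\nabla\psi|^2d\|T\|$ is finite and the density $\Theta_0:=\lim_{r\downarrow0}\Theta(r)$ exists. If $\mu\le\mu_0(\alpha)$, then $N\le C\|T\|(\bB_1)$.
\end{Proposition}

\begin{proof}
For $s\ge r/2$, use $F=(\eta_r-\eta_s)\psi$ in \eqref{e:div} and in the rescaled form of \eqref{e:var}. The general case of \eqref{e:mono} follows by dyadic summation. By \eqref{e:grad} we have $|\Theta(r)|\le Cr^{-2}\|T\|(\bB_r)\le CN$, so the integral is finite and the limit exists.

Since $\cos\psi+\psi\sin\psi\ge1$ and $|\eta''|^2\le C|\eta'|$, Young's inequality gives
\[
s^{-2}\int|\eta_s'|\,d\|T\|\le C\Theta(s)+C\int_{\bB_s}|\nabla\psi|^2d\|T\|.
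\]
Hence $\Theta_0\ge0$. By \eqref{e:mono}, the right side is then at most $C(\|T\|(\bB_1)+N\mu)$. Multiply by $s$ and integrate over $(0,r)$, using $\int_0^r|\eta_s'|\,ds/s=\eta_r/2$. We get $N\le C(\|T\|(\bB_1)+N\mu)$, which proves the last claim.
\end{proof}

\begin{Remark}
For $c\ne0$, the spiral $(e^{(1+ic)\tau}(\cos\theta,\sin\theta),\ ce^{2\tau}/2)$ is Legendrian and has constant $\psi$, but is not a cone. This is why \eqref{e:decay} must include $\psi^2$.
\end{Remark}

\begin{proof}[Proof that Theorem \ref{t:precise} implies Theorem \ref{t:main}]
Fix a Darboux chart with $\lambda'=-\lambda/2$. By compatibility, $g_x$ is a positive symplectic matrix at each point $x$. Hence $\Phi_x(z,t)=x\cdot(g_x^{-1/2}z,t)$ defines a normalized chart at $x$. Balls in these charts are uniformly comparable for $x$ in a compact set. If $g\in C^{0,2\alpha}$, then in each of them $T_{r_0}$ is $(Cr_0^\alpha,\alpha)$-almost minimizing at $0$, for small $r_0$.

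At $\|T\|$-almost every $x$ the Euclidean upper density is finite, and thus $N<\infty$. Proposition \ref{p:mono} gives $\|T\|(\bB_r(x))\le\Lambda r^2$ at these points, with $\Lambda$ locally uniform. They are dense in $\spt T$, so the bound holds at every interior point.

For the lower bound let $V(s)=\|T\|(\bB_s(x))>0$. For almost every small $s$, either $V'(s)\ge s\ge c\sqrt{V(s)}$, or the isoperimetric filling of the slice lies in $\bB_{Cs}(x)$ and minimality gives $V\le C(V')^2$. Thus $V(s)\ge cs^2$.

We have checked (a) and (b), with locally uniform constants. Finally, (c) holds for small $r_0$, because the integral in it is finite and scale invariant.
\end{proof}

\section{Classification of area-minimizing Legendrian cones}\label{s:4}

\begin{Proposition}\label{p:class}
Let $\gamma$ be a nonconstant closed horizontal Lipschitz curve in $\mathbb S^3\times\{0\}$, parametrized on $\mathbb S^1$ with constant speed. If $\Fill(\gamma)=L(\gamma)/2$, then $\gamma$ is a unitary image of some $\gamma_{p,q}$ with $|p-q|\le1$.
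\end{Proposition}

We first record a consequence.

\begin{Corollary}\label{c:class}
Let $\gamma_i$ be countably many closed horizontal curves in $\mathbb S^3\times\{0\}$, and suppose $Z=\sum_i\cur{\gamma_i}$ satisfies $\Fill(Z)=\frac12\sum_iL(\gamma_i)<\infty$. Then the cone over $Z$ is area minimizing and has the form described in Theorem \ref{t:main}.
\end{Corollary}

\begin{proof}
The cone has mass at most $\frac12\sum_iL(\gamma_i)$ in $\bB_1$, so it is minimizing. By \eqref{e:cone} and subadditivity, every subfamily satisfies the same equality. Thus Proposition \ref{p:class} applies to each nonconstant $\gamma_i$, and there are finitely many of these. If two of them meet, it also applies to their concatenation. This curve is not simple, so it is a multiply covered great circle.
\end{proof}

We shall need coordinates adapted to $\gamma_{p,q}$. Put $m=pq$, $k=p+q$, and $G(y)=(q+y)(p-y)$ for $-q<y<p$. Write
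\[
z=\rho\,e^{ia}\Big(\sqrt{\tfrac{q+y}k}\,e^{ip\theta},\ \sqrt{\tfrac{p-y}k}\,e^{-iq\theta}\Big).
\]
Direct computation gives
\begin{gather}
\lambda=dt-\rho^2(da+y\,d\theta),\qquad|dz|^2=d\rho^2+\rho^2\Big((da+y\,d\theta)^2+G\,d\theta^2+\frac{dy^2}{4G}\Big),\label{e:metric}\\
\sqrt{G(y)}=\sqrt m+\frac{p-q}{2\sqrt m}\,y-\frac{k^2}{8m^{3/2}}\,y^2+O(|y|^3).\label{e:G}
\end{gather}
Let $v\in W^{2,\infty}((-\infty,0]\times\mathbb S^1)$ be independent of $\tau$ for $\tau\ll0$, with $|Dv|+|D^2v|\le\eps$ small. The formulas
\begin{equation}\label{e:graph}
\rho=e^\tau,\qquad y=v_\theta,\qquad a=-v-\tfrac12v_\tau,\qquad t=-\tfrac12e^{2\tau}v_\tau
\end{equation}
define a horizontal Lipschitz disk. By \eqref{e:metric},
\[
e^{-2\tau}|z_\tau|^2=1+\frac{(v_{\tau\tau}+2v_\tau)^2}4+\frac{v_{\tau\theta}^2}{4G},\qquad e^{-2\tau}|z_\theta|^2=G+\frac{v_{\tau\theta}^2}4+\frac{v_{\theta\theta}^2}{4G}.
\]
Expand $|z_\tau||z_\theta|$ and use $\int v_\theta\,d\theta=0$. The area of the disk is then at most
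\begin{equation}\label{e:area}
\pi\sqrt m+\frac{\cQ(v)}{8m^{3/2}}+C\eps\iint e^{2\tau}(|Dv|^2+|D^2v|^2),
\end{equation}
where
\[
\cQ(v)=\iint e^{2\tau}\big(v_{\theta\theta}^2-k^2v_\theta^2+2m\,v_{\tau\theta}^2+m^2(v_{\tau\tau}+2v_\tau)^2\big)\,d\theta\,d\tau.
\]

\begin{proof}[Proof of Proposition \ref{p:class}]
We regard $\gamma$ as a curve in $\mathbb S^3$ with $\langle i\gamma,\gamma'\rangle=0$. Let $\gamma_\eps$ be closed curves of the same kind, depending smoothly on $\eps$ in $W^{1,\infty}$, with $\gamma_0=\gamma$. Take a nonzero $\chi\in C_c^\infty(-\infty,0)$ with $\chi\ge0$, and set
\[
\Gamma(\tau,\sigma)=\gamma_{\eps\chi(\tau)}(\sigma),\qquad h=\langle i\Gamma,\Gamma_\tau\rangle,\qquad(z,t)=\big(e^{\tau+ih/2}\,\Gamma,\ \tfrac12e^{2\tau}h\big).
\]
Since $\langle iz,dz\rangle=e^{2\tau}(\frac12dh+h\,d\tau)=dt$, this is a horizontal disk bounded by $\gamma$. The function $h$ is $O(\eps)$ in $W^{1,\infty}$, while $\Gamma_\tau\perp\Gamma$ and $\Gamma_\sigma\perp i\Gamma$. Hence $|z_\tau|=e^\tau(1+O(\eps^2))$ and $|z_\sigma|=e^\tau(|\Gamma_\sigma|+O(\eps^2))$. The area is at most $\int e^{2\tau}L(\gamma_{\eps\chi(\tau)})\,d\tau+O(\eps^2)$, so the hypothesis forces $\frac d{d\eps}\big|_0L(\gamma_\eps)=0$.

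Now fix a Lipschitz $W:\mathbb S^1\to\C^2$ with $\oint\langle iW,\gamma'\rangle\ne0$, and let $V$ be Lipschitz with $\oint\langle iV,\gamma'\rangle=0$. The implicit function theorem gives $b(\eps)=O(\eps^2)$ such that the radial projection $z_\eps$ of $\gamma+\eps V+b(\eps)W$ to $\mathbb S^3$ satisfies $\oint\langle iz_\eps,z_\eps'\rangle=0$. The curves
\[
\gamma_\eps(\sigma)=z_\eps(\sigma)\exp\Big(-i\int_0^\sigma\langle iz_\eps,z_\eps'\rangle\Big)
\]
are closed and horizontal, with $|\gamma_\eps'|^2=|z_\eps'|^2+O(\eps^2)$. We conclude that $\oint(\langle\gamma',V'\rangle-|\gamma'|^2\langle\gamma,V\rangle)=0$ for all such $V$. Therefore
\[
\gamma''+|\gamma'|^2\gamma=\kappa\,i\gamma'
\]
for some $\kappa\in\R$. This equation has constant coefficients, so $\gamma=Ae^{ip\sigma}+Be^{-iq\sigma}$ with $p,q>0$. The identity $|\gamma|=1$ makes $A$ and $B$ Hermitian orthogonal. Horizontality gives $p|A|^2=q|B|^2$, and periodicity makes $p,q$ integers. Thus $\gamma$ is a unitary image of $\gamma_{p,q}$.

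Finally, for $v=e^{-\tau}\chi(\tau/R)\cos n\theta$ and large $R$,
\[
\cQ(v)=\pi R\,(n^2-p^2)(n^2-q^2)\int\chi^2+O(1).
\]
If an integer $n$ lay strictly between $p$ and $q$, a small multiple of $v$ would give $\Fill(\gamma)<\pi\sqrt m$ by \eqref{e:area}.
\end{proof}

\section{The epiperimetric inequality for horizontal cycles}

Let $\cD$ be the set of finite sums of square roots of nonnegative integers. It is closed under addition, and its bounded subsets are finite. For a horizontal cycle put
\[
K(Z)=\int|dt(\vec Z)|^2\,d\|Z\|.
\]

\begin{Proposition}\label{p:epi}
For every $L_0$ there are $c,C>0$ such that each compactly supported horizontal $1$-cycle $Z$ in $\{\rho=1\}$ with $\M(Z)\le L_0$ satisfies
\begin{equation}\label{e:epi}
\Fill(Z)\le\frac{\M(Z)}2-c\,\dist\Big(\frac{\M(Z)}{2\pi},\cD\Big)+CK(Z).
\end{equation}
\end{Proposition}

It follows from a decomposition lemma and an estimate near each $\gamma_{p,q}$.

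\begin{Lemma}\label{l:dec}
\begin{itemize}
\item[(i)] If closed horizontal curves $\gamma^j$ with bounded Lipschitz constants converge uniformly to $\gamma$, then $\gamma$ is horizontal and $\Fill(\cur{\gamma^j}-\cur\gamma)\to0$.
\item[(ii)] Let $Z^j$ be horizontal $1$-cycles with bounded masses and supports. Along a subsequence they have decompositions \eqref{e:dec} in which $\gamma^j_i\to\gamma_i$ uniformly for each $i$, and $\Fill(Z^j-\sum_i\cur{\gamma_i})\to0$. Constant curves are allowed here.
\end{itemize}
\end{Lemma}

\begin{Lemma}\label{l:near}
Let $\gamma^j$ be closed horizontal curves in $\{\rho=1\}$ which converge uniformly to $\gamma_{p,q}$, with $L(\gamma^j)\to2\pi\sqrt{pq}$. There are $c,C>0$ such that, for large $j$,
\[
\Fill(\gamma^j)\le\tfrac12L(\gamma^j)-c\,|L(\gamma^j)-2\pi\sqrt{pq}|+CK(\gamma^j),
\]
where $K(\gamma)=\int(t')^2$ in the arclength parametrization.
\end{Lemma}

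\begin{proof}[Proof of Proposition \ref{p:epi}]
In \eqref{e:dec} the quantities $\M$ and $K$ add, while $\Fill$ and $\dist(\cdot,\cD)$ are subadditive. So it suffices to treat one simple curve.

Suppose that curves $\gamma^j$, parametrized with constant speed, violate \eqref{e:epi} with $c=1/j$ and $C=j$. By Theorem \ref{t:iso}, their lengths are bounded away from zero and $K(\gamma^j)\to0$. After translations in $t$, a subsequence converges uniformly to a curve $\gamma$ in $\mathbb S^3\times\{0\}$, and its lengths converge. By Lemma \ref{l:dec}(i) and \eqref{e:cone},
\[
\Fill(\gamma)=\lim\Fill(\gamma^j)\ge\tfrac12\lim L(\gamma^j)\ge\tfrac12L(\gamma)\ge\Fill(\gamma).
\]
Hence $L(\gamma^j)\to L(\gamma)$, and $\gamma$ is a unitary image of some $\gamma_{p,q}$ by Proposition \ref{p:class}. This contradicts Lemma \ref{l:near}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:dec}]
(i) The equation $t'=\langle iz,z'\rangle$ passes to the limit. Divide $\mathbb S^1$ into $N$ equal arcs, and join corresponding division points of $\gamma^j$ and $\gamma$ by horizontal curves of length $o(1)$. This writes the difference as $N$ loops of length at most $C/N+o(1)$. By Theorem \ref{t:iso}, filling them costs at most $C/N+o(1)$.

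(ii) Order the curves by decreasing length, so that $L(\gamma_i^j)\le C/i$, and parametrize them with constant speed. A diagonal argument gives the limits. The curves with $i>N$ can be filled at total cost $C/N$, uniformly in $j$ and in the limit. Apply (i) to the others.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:near}]
We drop the index $j$; the symbol $o(\cdot)$ refers to $j\to\infty$.

\emph{Step 1: normalization.} Let $w=(2z_1\bar z_2,|z_1|^2-|z_2|^2)\in\C\times\R$ be the Hopf map. The vectors $\oint_\gamma w\times dw$ converge to the corresponding vector for $\gamma_{p,q}$, which is nonzero and lies on the third axis. After unitary maps tending to the identity, we may assume that they all lie on that axis.

Lift $\gamma$ to the coordinates of Section \ref{s:4}. Then $\theta$ has degree one, $a$ is periodic, and $y\to0$ uniformly. Horizontality and our normal form give
\[
\oint y\,d\theta=0,\qquad\oint\sqrt{G(y)}\,e^{ik\theta}\,dy=0.
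\]
In arclength, \eqref{e:metric} reads $1=t'^2+G\theta'^2+y'^2/(4G)$. Define
\[
f^2:=(1-\sqrt G\,\theta')^2+t'^2+\frac{y'^2}{4G}=2(1-\sqrt G\,\theta'),\qquad E:=\frac12\int f^2=L(\gamma)-\oint\sqrt G\,d\theta.
\]
Then $E\to0$ and $K=K(\gamma)\le2E$. If $E=0$, then $\gamma$ is congruent to $\gamma_{p,q}$ and \eqref{e:cone} suffices, so assume $E>0$. From $\oint y\,d\theta=0$ we get $\sup|y|\le C\sqrt E$. Integrating by parts in the second identity above, and using \eqref{e:G}, we find
\begin{equation}\label{e:length}
\oint y\,e^{ik\theta}d\theta=O(E),\qquad L(\gamma)=2\pi\sqrt m+E-\frac{k^2}{8m^{3/2}}\oint y^2d\theta+o(E).
\end{equation}
In particular $|L(\gamma)-2\pi\sqrt m|\le CE$. It remains to prove $\Fill(\gamma)\le L(\gamma)/2-cE+CK$.

\emph{Step 2: approximation by a graph.} Put $\eps=E^{1/8}$, and let $U$ be the open set where the uncentered maximal function of $f^2$ exceeds $\eps^2$. Then $|U|\le CE^{3/4}$. If $\sigma\notin U$, the increments from $\sigma$ to any other parameter satisfy
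\[
\Delta\theta=(1+O(\eps))\,\Delta\sigma/\sqrt m,\qquad|\Delta y|+|\Delta t|\le C\eps|\Delta\sigma|.
\]
So outside $U$ the coordinate $\theta$ is increasing, and $y,t$ are $C\eps$-Lipschitz functions of it.

Each component $I$ of $U$ corresponds to a $\theta$-interval of comparable length. There let $\tilde t$ be affine with the endpoint values of $t$. Let $\tilde y$ be the quadratic polynomial with the endpoint values of $y$ and with integral $\int_Iy\,d\theta$. Elsewhere let $\tilde y=y$ and $\tilde t=t$. The integral $\int_Iy\,d\theta$ differs from an endpoint value of $y$ times $\Delta\theta$ by $O(\eps|I|^2)$. Hence $\tilde y$ and $\tilde t$ are $C\eps$-Lipschitz.

Define $\tilde a$ by $d\tilde a=d\tilde t-\tilde y\,d\theta$ and $\tilde a=a$ at one point outside $U$. We obtain a closed horizontal curve $\tilde\gamma$ which coincides with $\gamma$ outside $U$. The difference consists of loops of length at most $C|I|$, so
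\begin{equation}\label{e:bad}
\Fill(\cur\gamma-\cur{\tilde\gamma})\le C|U|^2=o(E).
\end{equation}
Let $\varphi=\tilde t-\tilde a$, so that $\varphi'=\tilde y$. From now on primes denote derivatives in $\theta$, and $\|\cdot\|$ is the norm of $L^2(\mathbb S^1)$. Translating $t$ and multiplying $z$ by a unit complex number, we may assume that $\tilde t$ and $\varphi$ have mean zero. We have
\[
\|\tilde t'\|^2\le CK,\qquad\|\varphi''\|^2\le CE+C\eps^2|U|\le CE.
\]
Thus $\sup|\tilde y|\le C\sqrt E$, and \eqref{e:length} remains true with $\tilde y$ in place of $y$.

Fix an integer $N>k$. Split $\varphi=\varphi_l+\varphi_h$ into Fourier modes $|n|\le N$ and $|n|>N$. Outside the inserted intervals, the integral of $\varphi''^2$ is at most $8m^{3/2}E+o(E)$, by the definition of $E$. On them, the integral of $|\varphi''|$ is at most $C\eps|U|=o(\sqrt E)$, and so they contribute $o(\sqrt E)$ to each Fourier coefficient. Consequently
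\begin{equation}\label{e:low}
\|\varphi_l''\|^2\le8m^{3/2}E+o(E),\qquad\|\varphi_h\|_{H^{3/2}}^2\le CE/N.
\end{equation}

\emph{Step 3: the competitor.} Write $\varphi_l=\varphi_-+\varphi_0+\varphi_+$ according to whether $|n|<k$, $|n|=k$ or $|n|>k$. By \eqref{e:length}, $\|\varphi_0''\|\le CE$. The form $\mathfrak q(\phi)=\|\phi''\|^2-k^2\|\phi'\|^2$ satisfies $\pm\mathfrak q(\varphi_\pm)\ge c\|\varphi_\pm''\|^2$. Take a smooth $\chi:(-\infty,0]\to[0,1]$ which is $0$ near $0$ and $1$ for $\tau\le-1$, and put
\[
V=\varphi_l+b\,\chi(\tau)(\varphi_--\varphi_+).
\]
The terms of $\cQ(V)$ with $\tau$-derivatives are quadratic in $b$. Hence
\[
\cQ(V)\le\tfrac12\mathfrak q(\varphi_l)-(cb-Cb^2)\big(\|\varphi_-''\|^2+\|\varphi_+''\|^2\big).
\]
For a fixed small $b>0$ this gives, with $c_0\in(0,\frac12)$ independent of $N$,
\begin{equation}\label{e:gain}
\cQ(V)\le(\tfrac12-c_0)\|\varphi_l''\|^2-\tfrac{k^2}2\|\varphi_l'\|^2+o(E).
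\end{equation}
To match the remaining boundary data, choose an even mollifier $\varrho$ and set
\[
W(\tau,\theta)=(1-\chi(\tau))\int\big(\varphi_h(\theta+\tau s)-2\tau\,\tilde t(\theta+\tau s)\big)\varrho(s)\,ds.
\]
Then $W=\varphi_h$ and $W_\tau=-2\tilde t$ at $\tau=0$. This standard extension is bounded from $W^{2,\infty}\times W^{1,\infty}$ to $W^{2,\infty}$, by moving excess derivatives onto $\varrho$. It is bounded from $H^{3/2}\times H^{1/2}$ to $H^2$ by Plancherel's identity. Therefore
\[
\|W\|_{H^2}^2\le C(E/N+K),\qquad\|V\|_{W^{2,\infty}}+\|W\|_{W^{2,\infty}}\le C\eps+C_N\sqrt E=o(1).
\]
The disk \eqref{e:graph} generated by $v=V+W$ has boundary $\tilde\gamma$. Combining \eqref{e:area}, \eqref{e:bad}, \eqref{e:low} and \eqref{e:gain},
\[
\Fill(\gamma)\le\pi\sqrt m+(\tfrac12-c_0)E-\frac{k^2\|\varphi_l'\|^2}{16m^{3/2}}+C\Big(\frac E{\sqrt N}+\sqrt{EK}\Big)+o(E).
\]
On the other hand, \eqref{e:length} and \eqref{e:low} give
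\[
\tfrac12L(\gamma)\ge\pi\sqrt m+\tfrac12E-\frac{k^2\|\varphi_l'\|^2}{16m^{3/2}}-\frac{CE}N-o(E).
\]
The constants $C$ here do not depend on $N$. Choose $N$ large, then $j$ large, and apply Young's inequality to $\sqrt{EK}$.
\end{proof}

\section{Exclusion of spirals and proof of Theorem \ref{t:precise}}

With $r_1$ from Lemma \ref{l:comp}, set $M(s)=\|T\|(\bB_{r_1}\cap\{\rho<s\})$.

\begin{Lemma}\label{l:spiral}
Let $\delta\in(0,\frac1{10}]$. If $\eps_0=\eps_0(\delta,\Lambda,\alpha)$ is small enough, the hypotheses of Theorem \ref{t:precise} imply
\[
|\psi|\le\delta\ \text{ on }(\spt T\cap\bB_{r_1})\setminus\{0\},\qquad\Big|\frac{M(s)}{\pi s^2}-\Theta_0\Big|\le\delta\ \text{ for }s\le r_1/2.
\]
\end{Lemma}

\begin{proof}
Take currents $T^j$ satisfying the hypotheses with $\eps_0\to0$, and a subsequence with $\|T^j\|\rightharpoonup\nu$ in $\bB_1$. Use $F=e^\ell\chi(\ell)\sin\psi$ in \eqref{e:div} and \eqref{e:var}, where $\chi$ is constant near $-\infty$ and vanishes near $[0,\infty)$. Near the origin $F$ is a multiple of $t$, so it is admissible. In the limit we obtain $\int(\chi+\chi')\,d\nu=0$ for all such $\chi$. Hence $\nu(\bB_r)=\pi\vartheta r^2$ for a constant $\vartheta$.

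We claim that $\psi=0$ $\nu$-almost everywhere in $\bB_{2r_1}$. Fix $b>0$, and choose $\omega_j\to\infty$ with $\omega_j\int_{\bB_1}|\nabla\psi|\,d\|T^j\|\to0$. Let $Z^j_r=\partial(T^j\res\bB_r)$. For almost every $r<2r_1$,
\begin{equation}\label{e:fatou}
\nu(\bB_r)\le\liminf_j\int\Big(\frac\rho2+b+\omega_j|\nabla\psi|\Big)d\|Z_r^j\|.
\end{equation}
Indeed, suppose the lower limit is finite, and apply Lemma \ref{l:dec}(ii) to a subsequence realizing it. The oscillation of $\psi$ on each curve tends to zero. So $\psi$ and $\rr$, and with them $\rho$ and $t$, are constant on each limit curve. Now \eqref{e:fatou} follows from Lemma \ref{l:comp}, from \eqref{e:cone}, and from the lower semicontinuity of length.

Multiply \eqref{e:fatou} by $2/r$ and integrate over $(r',2r_1)$. With $A=\bB_{2r_1}\setminus\bB_{r'}$, Fatou's lemma, the coarea formula and \eqref{e:grad} give
\[
\nu(A)\le\int_A\Big(\cos\psi+\frac{2b}\rr\Big)d\nu.
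\]
Letting $b\to0$ proves the claim. It also follows that $\Theta(r_1)$, computed for $T^j$, tends to $\vartheta$. By \eqref{e:mono}, so do the densities $\Theta_0$.

The hypotheses are preserved by rescaling. If the first assertion failed, we could thus assume that it fails for $T^j$ at a point with $\rr=r_1$. By the lower bound in (b), a limit of these points lies in $\spt\nu$, contradicting the claim. Given the first assertion, we could likewise assume that the second fails at $s=r_1/2$. This contradicts $\nu(\bB_{r_1}\cap\{\rho<s\})=\pi\vartheta s^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:precise}]
We have $\Theta_0\le C\Lambda$. Apply Lemma \ref{l:spiral} with $\delta$ less than half the smallest gap of $\cD\cap[0,C\Lambda+2]$. Applied to the rescalings of $T$, the lemma also shows that $\psi\to0$ on $\spt T$ at the origin, and that $M(s)/(\pi s^2)\to\Theta_0$. For $r\le r_1/8$ define
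\[
A_r=\bB_{4r}\setminus\bB_{r/8},\qquad D(r)=\int_{A_r}|\nabla\psi|^2d\|T\|,\qquad P(r)=\int_{A_r}\frac{\psi^2}{\rr^2}\,d\|T\|.
\]

\emph{Step 1: the estimate on an annulus.} We show that
\begin{equation}\label{e:key}
\int_{\bB_r\setminus\bB_{r/2}}\frac{\psi^2}{\rr^2}\,d\|T\|+\frac1r\int_{r/2}^r\dist\Big(\frac{M(s)}{\pi s^2},\cD\Big)ds\le C\omega(r),
\end{equation}
where $\omega(r)=D(r)+\sqrt{D(r)P(r)}+\mu r^\alpha$. Rescale so that $r=1$, keeping the notation $\omega$ and writing $\mu'$ for $\mu r^\alpha$. Choose $\kappa\in C_c^\infty(\frac14,2)$ with $\kappa\ge0$ and $\kappa\ge1$ on $[\frac13,1]$, and put $h(s)=\int_s^\infty\kappa$. For $|\psi|\le\frac15$ let
\[
F(\ell,\psi)=e^\ell\cos\psi\int_0^\psi\frac{h(e^{\ell/2}\sqrt{\cos\xi})}{\cos^2\xi}\,d\xi.
\]
Outside this range, interpolate with $2t\,h(\rr)$ by a cutoff in $\psi$; this does not affect $F$ near $\spt T$. Then $F=2h(0)t$ in $\bB_{1/4}$, and $F$ has compact support in $\bB_4$. Near $\spt T$ it is odd in $\psi$ and satisfies $F_\psi\cos\psi+F\sin\psi=e^\ell h(\rho)$. In particular the coefficient of $\nabla\ell\cdot\nabla\psi$ in \eqref{e:div} is $O(|\psi|)$. So \eqref{e:div} and \eqref{e:var} yield
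\begin{equation}\label{e:balance}
\Big|\int\tfrac12\rho\,\kappa(\rho)\,d\|T\|-\int\kappa(s)M(s)\,ds\Big|\le C\omega.
\end{equation}
Let $Z_s$ be the slice at $\rho=s$, and write $L(s)=\M(Z_s)$ and $K(s)=K(Z_s)$. On $Z_s$ we have $t=\frac12s^2\tan\psi$, and hence $\int\kappa K\,ds\le C\omega$. By Lemma \ref{l:comp} and Proposition \ref{p:epi}, for a suitable $C_1$ and almost every $s\in(\frac14,2)$,
\begin{equation}\label{e:Delta}
\Delta(s):=\tfrac12sL(s)-M(s)+C_1(K(s)+\mu')\ \ge\ c\,\dist\Big(\frac{L(s)}{2\pi s},\cD\Big).
\end{equation}
Here we take $L_0=32\Lambda/s$ after rescaling the slice. If $L(s)>32\Lambda$, then \eqref{e:Delta} is immediate from $M(s)\le8\Lambda s$. The coarea formula and \eqref{e:balance} now give
\begin{equation}\label{e:sum}
\int\tfrac12\rho\,\kappa(\rho)(1-|\nabla\rho|)\,d\|T\|+\int\kappa\Delta\,ds\le C\omega.
\end{equation}
From $t=\frac12\rho^2\tan\psi$ and \eqref{e:grad} we obtain, on $\spt T\cap A_1$,
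\[
\psi^2\le C(|\nabla t|^2+|\nabla\psi|^2)\le C(1-|\nabla\rho|+|\nabla\psi|^2).
\]
Moreover \eqref{e:Delta} implies $\dist(M(s)/(\pi s^2),\cD)\le C(\Delta(s)+K(s)+\mu')$. Thus \eqref{e:sum} proves \eqref{e:key}.

\emph{Step 2: decay.} Since $\omega(r)\to0$, \eqref{e:key} shows that $\Theta_0\in\cD$. By the choice of $\delta$, the distance in \eqref{e:key} therefore equals $|M(s)/(\pi s^2)-\Theta_0|$. In the rescaled picture, $\ell=2\log\rho+O(\psi^2)$, and so
\[
\Theta(r)=-\frac1\pi\int\frac{\eta'(2\log s)}{s^2}\,dM(s)+O(D(r)+P(r)).
\]
The main term equals $\Theta_0$ when $M(s)=\pi\Theta_0s^2$. Integrating by parts and using \eqref{e:key}, we bound $|\Theta(r)-\Theta_0|$ by $C(D(r)+P(r)+\mu r^\alpha)$. Then \eqref{e:mono} gives
\begin{equation}\label{e:X}
\int_{\bB_{4r}}|\nabla\psi|^2d\|T\|\le C(D(r)+P(r)+\mu r^\alpha).
\end{equation}
Next, \eqref{e:key} and Young's inequality give
\[
\int_{\bB_r\setminus\bB_{r/2}}\frac{\psi^2}{\rr^2}\,d\|T\|\le\frac{P(r)}{10}+C(D(r)+\mu r^\alpha).
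\]
Sum this over the radii $2^{-j}r$, $0\le j\le j_0$. Each dyadic annulus lies in at most five of the sets $A_{2^{-j}r}$, so we can absorb all the terms $P$ except those from two annuli at either end. The inner ones tend to zero as $j_0\to\infty$. Denote by $Y(r)$ the left side of \eqref{e:decay}. With \eqref{e:X} we conclude that $Y(r)$ is finite and
\[
Y(r/8)\le C(D(r)+P(r)+\mu r^\alpha)=C\big(Y(4r)-Y(r/8)\big)+C\mu r^\alpha.
\]
In particular $Y(1)\le C$ and $Y(r/8)\le\frac C{C+1}Y(4r)+\mu r^\alpha$. Iteration proves \eqref{e:decay}.

\emph{Step 3: convergence.} The generator of the dilations is the horizontal lift of $z$ plus $2t\,\partial_t$. Its component normal to a Legendrian plane has length at most $|\nabla t|+2|t|$. For small $r$ and $s\in[r/2,r]$, the homotopy formula gives
\[
\mathbf d(T_r,T_s)\le C\int_{\bB_1}(|\nabla t|+|t|)\,d\|T_r\|\le C\int_{\bB_1}\Big(|\nabla\psi|+\frac{|\psi|}\rr\Big)d\|T_r\|\le C\sqrt{Y(r)}.
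\]
Summing dyadically, we find that $T_r$ converges to an integral cycle $S$ and that \eqref{e:flat} holds. The limit is dilation invariant and supported in $\{t=0\}$. It is therefore the cone over $Z=\partial(S\res\bB_1)$.

\emph{Step 4: the limit cone.} By \eqref{e:sum} there are radii $s_j\downarrow0$ at which the rescaled quantities $\Delta$ and $K$ tend to zero. Let $Z^j$ be the corresponding slices, rescaled to lie in $\{\rho=1\}$. Then $\M(Z^j)\to2\pi\Theta_0$, and $\liminf\Fill(Z^j)\ge\pi\Theta_0$ by Lemma \ref{l:comp}. Limits of the measures $\|T_{s_j}\|$ do not charge $\{\rho=1\}$, so $Z^j\to Z$. By Lemma \ref{l:dec}(ii), $Z=\sum_i\cur{\gamma_i}$ with horizontal curves in $\mathbb S^3\times\{0\}$, and
\[
\pi\Theta_0\le\Fill(Z)\le\|S\|(\bB_1)\le\tfrac12\sum_iL(\gamma_i)\le\pi\Theta_0.
\]
Corollary \ref{c:class} shows that $S$ is minimizing and has the required form. Any limit $\nu$ of the measures $\|T_r\|$ satisfies $\nu\ge\|S\|$ and $\nu(\bB_s)=\pi\Theta_0s^2=\|S\|(\bB_s)$. Hence $\|T_r\|\rightharpoonup\|S\|$, and the lower bound in (b) gives the convergence of the supports.
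\end{proof}

\section{Splitting and isolated singularities}

\begin{proof}[Proof of Corollary \ref{c:main}]
(i) Choose disjoint dilation-invariant open neighborhoods of the sets $\spt S_j\setminus\{0\}$. By Hausdorff convergence they cover $\spt T\setminus\{x\}$ near $x$. Let $T_j$ be the restriction of $T$ to the $j$-th one. Near $x$ its boundary is a flat $1$-chain supported at a point, and so vanishes. The masses add, so each $T_j$ is minimizing.

(iii) Denote densities by $\Theta_0(\cdot)$. Let $r_k\downarrow0$, and let $x_k\in\spt T_{r_k}$ converge to a point $x_*$ near which $S$ is a smooth surface with multiplicity $Q$. The currents and their masses converge, so the associated varifolds converge by Reshetnyak's theorem. Hence $\Theta(s)$, computed for $T_{r_k}$ in the chart at $x_k$, tends to the same quantity for $S$ at $x_*$. The latter tends to $Q$ as $s\downarrow0$. By \eqref{e:mono},
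\begin{equation}\label{e:usc}
\limsup_k\Theta_0(x_k)\le Q.
\end{equation}
If $S$ is not a multiple of one plane, all its multiplicities are strictly smaller than $\Theta_0(x)$. Applying \eqref{e:usc} with $\rr(x_k)=1$, we see that $x$ is isolated among points of the same density. All densities lie in the countable set $\cD$, which proves (iii).

(ii) Replace $T$ by $T_j$. Let $x_*$ be a smooth point of $S=S_j$, possibly the origin if $S$ is a plane. Since $Q=1$ and the least element of $\cD$ above $1$ is $\sqrt2$, \eqref{e:usc} shows that for small $r$ every point $x'\in\spt T_r$ near $x_*$ has density $1$. Its tangent cone is thus a plane $\Pi_{x'}$ with multiplicity one.

The same comparison and \eqref{e:mono} show that hypothesis (c) holds at all these points at one fixed scale. By \eqref{e:decay}, \eqref{e:flat} and Lemma \ref{l:spiral}, their blow-ups converge to $\Pi_{x'}$ uniformly in $x'$, both as currents and in mass. By the lower density bound, the supports also converge uniformly. It follows that $\Pi_{x'}$ is continuous in $x'$. Since $T_r$ is close to $S$ at any fixed scale, $\Pi_{x'}$ is close to the tangent plane $\Pi$ of $S$ at $x_*$.

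Let $(z',t')$ and $(z'',t'')$ be two such points, at Kor\'anyi distance $d$. Uniformly as $d\to0$,
\[
\dist(z''-z',\Pi_{(z',t')})=o(d),\qquad t''-t'-\langle iz',z''-z'\rangle=o(d^2).
\]
So the projection of $z$ onto $\Pi$ is injective, with Lipschitz inverse, on $\spt T_r$ in a neighborhood of $x_*$ independent of $r$. By the constancy theorem it covers a neighborhood of the image of $x_*$, with multiplicity one. The two relations above show that this graph is $C^1$. If $S$ is a plane, take $x_*=0$. If it is a Schoen--Wolfson cone, cover its link by finitely many such neighborhoods and let $r$ range over all small radii.
\end{proof}

\end{document}
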